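\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{hyperref}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}{Lemma}[section]
\newtheorem{prop}{Proposition}[section]
\theoremstyle{definition}
\newtheorem{remark}{Remark}[section]
\numberwithin{equation}{section}

\renewcommand{\leq}{\leqslant}
\renewcommand{\geq}{\geqslant}
\newcommand{\eps}{\varepsilon}
\newcommand{\Zz}{\mathbb{Z}}
\newcommand{\Qq}{\mathbb{Q}}
\newcommand{\Rr}{\mathbb{R}}
\newcommand{\Cc}{\mathbb{C}}
\newcommand{\Ff}{\mathbb{F}}
\newcommand{\Pp}{\mathbb{P}}
\newcommand{\Ee}{\mathbb{E}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\cX}{\mathcal{X}}
\newcommand{\cY}{\mathcal{Y}}
\newcommand{\cP}{\mathcal{P}}
\newcommand{\cB}{\mathcal{B}}
\newcommand{\fa}{\mathfrak{a}}
\newcommand{\fc}{\mathfrak{c}}
\newcommand{\fd}{\mathfrak{d}}
\newcommand{\fl}{\mathfrak{l}}
\newcommand{\fm}{\mathfrak{m}}
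\newcommand{\fn}{\mathfrak{n}}
\newcommand{\fp}{\mathfrak{p}}
\newcommand{\bL}{\mathbf{L}}
\newcommand{\bb}{\mathbf{b}}
\newcommand{\bx}{\mathbf{x}}
\newcommand{\bv}{\mathbf{v}}
\newcommand{\bA}{\mathbf{A}}
\newcommand{\Nm}{\mathrm{N}}
\DeclareMathOperator{\SL}{SL}
\DeclareMathOperator{\PGL}{PGL}
\DeclareMathOperator{\Ht}{ht}
\DeclareMathOperator{\Dp}{dp}
\DeclareMathOperator{\adj}{adj}

\begin{document}

\title{Sparse mixing for horocycles and Heegner points}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Under natural Diophantine conditions, shifted discrete horocycles modulo $q$ equidistribute jointly as soon as they contain $\exp((\log\log q)^3)$ points. The analogue holds for the translates of a tuple of Heegner points by ideals of small norm. We deduce that discrete horocycles parametrized by polynomials equidistribute jointly for almost all moduli.
\end{abstract}

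\maketitle

\section{Introduction}

\subsection{Main results}

Let $X=\SL_2(\Zz)\backslash\mathbb{H}$ be the modular curve with its hyperbolic probability measure. Long closed horocycles equidistribute on $X$ by a theorem of Sarnak \cite{Sa}, and bounds for Hecke eigenvalues give the same for their discrete models $\{(a+i)/q \mid a \bmod q\}$. Duke's theorem \cite{Du} is the corresponding statement for Heegner points. Michel and Venkatesh \cite{MV} asked for two refinements of it. One is \emph{mixing}: a point and its shift by a fixed ideal class should become independent. The other is \emph{sparse equidistribution}: a small part of the orbit should already be equidistributed. In this paper we obtain both properties at once, for initial segments of the orbit.

For $\bb\in\Zz^d$ put
$$H_{q,\bb}(N)=\Big\{\Big(\frac{ab_1+i}{q},\dots,\frac{ab_d+i}{q}\Big)\ \Big|\ 1\leq a\leq N\Big\}\subseteq X^d,$$
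and let $s(q;\bb)$ be the least value of $|s|+|t|$ over all $(s,t)\neq(0,0)$ with $sb_j+tb_{j'}\equiv0 \pmod q$ for some $j\neq j'$. (Points are counted with multiplicity, and an empty minimum is $\infty$.) Blomer and Michel \cite{BM} proved that the complete sets $H_{q,\bb}(q)$ equidistribute when $q$ is prime and $s(q;\bb)\to\infty$, and Assing \cite{As} extended this to general moduli. The problem from which \cite{BM} starts, however, concerns the incomplete sets, which govern the bilinear sums in the work of Sarnak and Ubis \cite{SU}. Our first result treats these for almost the whole range of $N$.

\begin{theorem}\label{main1}
Fix $d\geq1$ and $\eps>0$. Let $q\to\infty$ through arbitrary integers, let $\exp((\log\log q)^3)\leq N\leq q$, and suppose that
\begin{equation}\label{dio1}
\min_{c\geq1}\Big(\frac{c}{q^{1/2}}+Nq^{1/2}\Big\|\frac{cb_j}{q}\Big\|\Big)\geq N^{\eps}\qquad(1\leq j\leq d).
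\end{equation}
If $s(q;\bb)\to\infty$, then $H_{q,\bb}(N)$ equidistributes in $X^d$ with respect to the product measure.
\end{theorem}

Here $c$ runs over integers and $\|\cdot\|$ is the distance to the nearest integer. Condition \eqref{dio1} keeps the points out of the cusp: if its left side tends to $0$, they all escape. It is automatic when $(b_j,q)=1$ and $N\geq q^{1/2+\eps}$, so Theorem \ref{main1} contains the discrete case of \cite{BM}. In turn, Theorem \ref{main1} is the case $\alpha_j=b_j/q$, $Y=q$ of the following result.

\begin{theorem}\label{main2}
Fix $d\geq1$ and $\eps>0$. Let $Y\to\infty$, let $\exp((\log\log Y)^3)\leq N\leq Y^{1/\eps}$, and let $\alpha_1,\dots,\alpha_d\in\Rr$ (which may vary) satisfy
\begin{equation}\label{dio2}
\min_{c\geq1}\big(cY^{-1/2}+NY^{1/2}\|c\alpha_j\|\big)\geq N^{\eps}\qquad(1\leq j\leq d)
\end{equation}
and
$$\min_{j\neq j'}\ \min_{s,t\in\Zz\setminus\{0\}}\big(|s|+|t|+NY\|s\alpha_j+t\alpha_{j'}\|\big)\to\infty.$$
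Then the points $(n\alpha_1+i/Y,\dots,n\alpha_d+i/Y)$, $1\leq n\leq N$, equidistribute in $X^d$.
\end{theorem}

For instance, by Roth's theorem this applies with $Y=N^\nu$, for every $\nu>0$, to fixed algebraic irrationals such that $1,\alpha_j,\alpha_{j'}$ are linearly independent over $\Qq$ for $j\neq j'$.

Now let $K$ be an imaginary quadratic field of discriminant $D$. For a fractional ideal $\fa$, let $z_\fa$ be the associated Heegner point in the standard fundamental domain.

\begin{theorem}\label{main3}
Fix $d\geq1$ and $\eps>0$. Let $|D|\to\infty$ and $\exp((\log\log|D|)^3)\leq N\leq|D|$. Let $\fa_1,\dots,\fa_d$ be fractional ideals with $\operatorname{Im}z_{\fa_j}\leq N^{1-\eps}$. Suppose that for $j\neq j'$ the least norm of an integral ideal in the class of $\fa_j\fa_{j'}^{-1}$ tends to infinity. Then the points
$$(z_{\fn\fa_1},\dots,z_{\fn\fa_d}),\qquad \fn\subseteq\mathcal{O}_K,\quad \Nm\fn\leq N,$$
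equidistribute in $X^d$.
\end{theorem}

There is no average over the starting point. For $N=|D|$ and $\eps=1/2$ every starting point is allowed, and averaging over the class group recovers the mixing conjecture of \cite{MV} for $X$. The proof of Theorem \ref{main3} uses the recent theorem \cite[Theorem 1.1]{OA} that Dirichlet $L$-functions have no zeros in $\Re s>7/8$. The other theorems of this introduction are independent of it.

Blomer and Michel also ask what happens when the linear relation between the coordinates is replaced by a general algebraic one, and they report a solution for monomials, due to Einsiedler, Lindenstrauss and Michel. We settle the case of polynomial curves for almost all moduli.

\begin{theorem}\label{main4}
Let $h_1,\dots,h_d\in\Zz[T]$ be non-constant, with $h_{j'}\notin\Qq h_j+\Qq$ for $j\neq j'$. As $q\to\infty$ in a suitable set of natural density one, the sets
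$$\Big\{\Big(\frac{h_1(a)+i}{q},\dots,\frac{h_d(a)+i}{q}\Big)\ \Big|\ a\bmod q\Big\}$$
equidistribute in $X^d$.
\end{theorem}

\begin{remark}
The lower bound for $N$ in Theorem \ref{main2} is not far from optimal. Take $d=1$, $c=\mathrm{lcm}(1,\dots,N)$, $\alpha=1/c$ and $Y=c^2/N$, so that $N\sim\frac12\log Y$. Then \eqref{dio2} holds with $\eps=1/2$, but $n\alpha+i/Y$ is equivalent to a point of imaginary part $n^2/N$, and all the mass escapes.
\end{remark}

\begin{remark}
For $d\leq2$, Theorems \ref{main1}--\ref{main3} are proved without measure rigidity. For products of smooth compactly supported test functions the error is $O(s^{-c}+(\log N)^{-c})$, where $c>0$ and $s$ is the minimum that is assumed to tend to infinity. The Ramanujan--Petersson conjecture is not needed.
\end{remark}

\begin{remark}
For $d=1$ and $Y=N^\nu$, the points of Theorem \ref{main2} were studied by Marklof and Str\"ombergsson \cite{MaS}, whose method for a given $\alpha$ stops short of $\nu=2$. Hille \cite{Hi} has recently reached $\nu=2$. The mixing conjecture was proved conditionally by Khayutin \cite{Kh} and by Blomer, Brumley and Khayutin \cite{BBK}, and recently by Kim \cite{Ki} on the basis of \cite{OA}. Kim's theorem is qualitative and concerns two factors and the whole class group; unlike ours, it covers non-maximal orders and all quaternion algebras over $\Qq$. The sparse equidistribution theorems coming from subconvexity, such as \cite{HM}, concern one factor and at least $|D|^{1/2-\delta}$ points for a small $\delta>0$.
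\end{remark}

\begin{remark}
Three related questions are not settled here. Our rate is too weak to give the equidistribution of the prime Hecke points of \cite{SU}. Theorem \ref{main4} says nothing about prime moduli. Finally, we do not treat orbits of arbitrary small subgroups of the class group, which are the subject of the sparse equidistribution conjecture in \cite{MV}.
\end{remark}

\subsection{Principle of the proof}

In all four theorems we have $d$ lattices, each with a marked direction $v_j\in\Pp^1(K)$, where $K$ is $\Qq$ or imaginary quadratic. A prime $\fp$ acts by passing to the Hecke neighbours selected by $\bv=(v_1,\dots,v_d)$ modulo $\fp$. Suppose for simplicity that no two of the lattices are related by a small isogeny. A typical index factors as $\fn=\fm\,\fl\,\fp_0\fp_1\cdots\fp_d$, with primes of rapidly increasing size.

The first two primes are used as in the work of Hille \cite{Hi}, to whom this step is due; a related large deviation estimate appears in \cite{Ki}. On a congruence cover, the average over a few primes $\fl$ is close to its mean outside a very small set. Hence only a very small proportion of all neighbours at $\fp_0$ are bad. It remains to show that the neighbour selected by $\bv$ is usually not among them.

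In \cite{Hi} and \cite{Ki} the exceptional set is handled by counting pairs of points with the same label. We do not know how to make such a count for a sparse set in several factors, and we replace it by two algebraic arguments. First, by the polynomial method of Helfgott--Venkatesh \cite{HV} and Walsh \cite{Wa}, all $\bv$ that are bad for many $\fp_0$ lie on one hypersurface of controlled degree in $(\Pp^1)^d$. Second, the primes $\fp_1,\dots,\fp_d$ move $\bv$ off any such hypersurface. This is an escape from subvarieties in the spirit of Eskin--Mozes--Oh \cite{EMO}, in which each prime gains one dimension. Its arithmetic input is Lemma \ref{coset}: the matrices by which the primes act do not concentrate on a coset of a proper algebraic subgroup of $\PGL_2^d$.

Lattices related by small isogenies are kept together on a Hecke correspondence. These correspondences are treated at the end by standard arguments.

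\section{Marked lattices}

\subsection{Definitions and the general theorem}

The group $G=\SL_2(\Rr)$ acts on $\Cc=\Rr^2$ and on the space $\cX$ of lattices of covolume $1$, preserving a probability measure $\mu$. The lattice $y^{-1/2}(\Zz+\Zz z)$, where $y=\operatorname{Im}z$, lies above $z\in X$. For linear maps, $\|\cdot\|$ denotes the operator norm. A \emph{test function} is a function $f:\cX\to[-1,1]$ with $|f(gx)-f(x)|\leq\|g-1\|$ for $g\in G$.

Put $\Ht(L)=\max_{0\neq w\in L}|w|^{-2}$. For each $L\in\cX$ we fix a positively oriented \emph{reduced basis} $e_1,e_2$, so that $|e_1|=\Ht(L)^{-1/2}\ll1$ and $|e_2|\ll\Ht(L)^{1/2}$.

Let $K\subset\Cc$ be $\Qq$ or an imaginary quadratic field. A \emph{marking} of $L$ is an $\Rr$-linear map $\lambda:\Cc\to K\otimes\Rr$, required to be $\Cc$-linear if $K\neq\Qq$, such that $\fc=\lambda(L)$ is a non-zero fractional ideal of $K$. For a non-zero integral ideal $\fn$ put
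$$L[\fn]=(\Nm\fn)^{-1/2}\{w\in L\mid\lambda(w)\in\fn\fc\}\in\cX,$$
marked by $(\Nm\fn)^{1/2}\lambda$. Then $L[\fm][\fn]=L[\fm\fn]$. The \emph{depth} of $L$ is
$$\Dp(L)=\|\lambda\|^2(\Nm\fc)^{-2/[K:\Qq]}.$$

An \emph{isogeny} $L'\to L$ is an invertible $\Rr$-linear map $\phi$ with $\phi(L')\subseteq L$ and $\lambda\circ\phi\in K\lambda'$. It is then also an isogeny $L'[\fn]\to L[\fn]$ for every $\fn$. Let $\sigma(L,L')$ be the least norm of an isogeny. This is symmetric (pass to the adjugate), and $\sigma(L,L'')\leq\sigma(L,L')\sigma(L',L'')$.

Explicitly, if $K\neq\Qq$, then $L[\fn]$ lies above $z_{\fn\fc}$, the depth is $\frac12|D|^{1/2}$, and $\sigma(L,L')^2$ is the least norm of an integral ideal in the class of $\fc'\fc^{-1}$.

If $K=\Qq$, then up to a rotation and a rescaling of $\lambda$ we have
\begin{equation}\label{model}
L=W\big(\Zz+\Zz(\alpha+i/W^2)\big),\qquad\lambda=W\operatorname{Im},\qquad W^2=\Dp(L).
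\end{equation}
The lattice $L[m]$ lies above $m\alpha+im/W^2$ and has depth $W^2/m$. The isogenies $L'[m]\to L[m]$ are the matrices
\begin{equation}\label{isog}
\begin{pmatrix}sW/W'&WW'(t\alpha-s\alpha'+\rho)\\0&tW'/W\end{pmatrix},\qquad s,t\in\Zz\setminus\{0\},\quad\rho\in\tfrac1m\Zz.
\end{equation}

We will deduce everything from the following statement, in which $\Ee$ denotes an average.

\begin{theorem}\label{general}
Fix $d\geq1$ and $0<\eps<1$. Let $N\geq3$ and $Q=\exp\exp(2(\log N)^{1/3})$. Let $\bL=(L_1,\dots,L_d)$ be marked lattices over $K$ such that
\begin{equation}\label{hyp}
\Ht(L_j)\leq N^{1-\eps},\qquad N^\eps\leq\Dp(L_j[\fn])\leq Q\quad\text{whenever }\Nm\fn\leq N.
\end{equation}
Put $\sigma=\min_{j\neq j'}\sigma(L_j,L_{j'})$, and let $\Phi=f_1\otimes\dots\otimes f_d$ be a product of test functions. Then
$$\Ee_{\Nm\fn\leq N}\,\Phi(\bL[\fn])=\int_{\cX^d}\Phi\,d\mu^{\otimes d}+o(1)$$
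as $\min(N,\sigma)\to\infty$, uniformly in $K$, $\bL$ and $\Phi$. If $d\leq2$, the error is $O(\sigma^{-c}+(\log N)^{-c})$ with an absolute $c>0$.
\end{theorem}

Until the end of its proof we keep these hypotheses and assume that $N$ is large. Implied constants may depend on $d$ and $\eps$.

\subsection{Coordinates}

For a marked lattice $L$ let $v(L)\in K^2$ be the column vector with entries $\lambda(e_1),\lambda(e_2)$. These generate $\fc$. If $\fp$ is a prime ideal of degree one and norm $p$, then $\fc/\fp\fc\simeq\Ff_p$. Hence $v=v(L)$ has a reduction $v\bmod\fp\in\Pp^1(\Ff_p)$, and
\begin{equation}\label{neighbour}
L[\fp]=p^{-1/2}\{m_1e_1+m_2e_2\mid m\in\Zz^2,\ m\cdot v\equiv0\bmod\fp\}.
\end{equation}
Let $0\neq w\in L$. If $\lambda(w)=0$, then $K=\Qq$ and $|w|^2\geq\Dp(L)$ by \eqref{model}. Otherwise $\lambda(w)\fc^{-1}$ is a non-zero integral ideal, whence $|w|^2\Dp(L)\geq1$. In particular $\Ht(L)\leq\Dp(L)$ whenever $\Dp(L)\geq1$.

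\begin{lemma}\label{divisors}
Let $v_1,\dots,v_k$, with $k\leq d$, be the coordinates of marked lattices with depths in $[1,Q]$. Let $F$ be an integral polynomial, homogeneous of degree at most $\Delta\geq1$ in each of $k$ pairs of variables, and let $|F|$ be the sum of the absolute values of its coefficients. If $F(v_1,\dots,v_k)\neq0$, then $F(v_1,\dots,v_k)\equiv0\bmod\fp$ for only $O(\log|F|+\Delta\log Q)$ prime ideals $\fp$.
\end{lemma}

\textbf{Proof.} Let $\Delta_j$ be the degrees. The congruence means that $\fp$ divides the integral ideal $F(v_1,\dots,v_k)\prod_j\fc_j^{-\Delta_j}$. The reduced basis vectors have length $O(Q^{1/2})$, so this ideal has norm at most $|F|^2Q^{O(\Delta)}$. \qed

\subsection{Choice of parameters}\label{parameters}

Write $\cL=\log N$ and $E(a)=\exp(\cL^a)$, so that $\log Q=E(1/3)^2$. We use constantly that $E(a)^{O(1)}\leq E(a')$ for fixed $a<a'$. Put
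$$\eta=\frac1{100d^3},\qquad H=E(0.35).$$
By the pigeonhole principle there is $a\geq0.85$ with $a+(2d+4)\eta\leq0.91$ such that none of the numbers $\sigma(L_j,L_{j'})$ lies in the interval $(E(a),E(a+(2d+4)\eta)]$. Put
$$Z_0=E(a),\qquad Z=E(a+(2d+3)\eta).$$
Then $\sigma(L_j,L_{j'})\leq Z_0$ defines an equivalence relation on the indices, and inequivalent indices satisfy $\sigma(L_j,L_{j'})\geq Z^{12}$.

After renumbering, let $1,\dots,k$ represent the classes, and let $\pi(j)\leq k$ be the representative of $j$. Fix isogenies
$$\phi_j:L_j\to L_{\pi(j)},\qquad\|\phi_j\|\leq Z_0,$$
with $\phi_j=1$ for $j\leq k$, and put $M_0=\prod_j|\det\phi_j|\leq Z_0^{2d}$.

For $\bL'=\bL[\fm]$ with $\Nm\fm\leq N$ we write $\bv(\bL')=(v(L'_1),\dots,v(L'_k))$, which we also regard as a point of $\Pp^1(\Cc)^k$. We call $\bL'$ \emph{admissible} if
$$\Ht(L'_j)\leq H\quad(j\leq k),\qquad\sigma(L'_j,L'_{j'})>Z\quad(j<j'\leq k).$$

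\begin{lemma}\label{norelation}
Let $\bL'$ be admissible and $\bv(\bL')=(v_1,\dots,v_k)$. Let $F\neq0$ be a linear or quadratic form in one $v_j$, or a bilinear form in $v_j,v_{j'}$ with $j\neq j'$. If its coefficients are integers bounded by $Z^{1/2}$, then $F$ does not vanish at $\bv(\bL')$.
\end{lemma}

\textbf{Proof.} A vanishing linear form gives $0\neq w\in L_j'$ in the kernel of the marking with $|w|^2\ll ZH$. This contradicts $\Dp(L_j')\geq N^\eps$.

A vanishing quadratic form has, if $K=\Qq$, a vanishing linear factor with coefficients bounded by $Z^{1/2}$. If $K\neq\Qq$, it is a multiple of a primitive form of discriminant $D$, which is impossible since $|D|\geq N^{2\eps}$.

A bilinear form can be written $\det(Cv_j,v_{j'})$ with an integer matrix $C\neq0$. If $C$ has rank one, the form is a product of two linear forms. If $C$ is invertible and the form vanishes, consider the linear map that sends the reduced basis of $L'_{j'}$ to the two vectors of $L'_j$ whose coordinates are the rows of $C$. It is an isogeny of norm $O(Z^{1/2}H)$, contrary to admissibility. \qed

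\begin{lemma}\label{counts}
Let $N/Z\leq M\leq N$, and let $\Omega$ count prime ideal factors with multiplicity.

\textup{(a)} There are $O(MH^{-1/2})$ ideals $\fm$ with $\Nm\fm\leq M$, $\Omega(\fm)\leq\cL^{0.01}$ and $\Ht(L_j[\fm])>H$.

\textup{(b)} Let $2\leq T\leq Z$ and $\sigma(L_j,L_{j'})\geq T^{12}$. There are $O(M/T)$ ideals $\fm$ with $\Nm\fm\leq M$ and $\sigma(L_j[\fm],L_{j'}[\fm])\leq T$, and none if $K\neq\Qq$.
\end{lemma}

\textbf{Proof.} (a) For such an $\fm$ there is $0\neq w\in L_j$ with $|w|^2<\Nm\fm/H$ and $\fm\mid\lambda_j(w)\fc_j^{-1}$. We have $\lambda_j(w)\neq0$ because $\Dp(L_j[\fm])\geq1$. By \eqref{hyp} the number of possible $w$ is
$$\ll M/H+(M\Ht(L_j)/H)^{1/2}\ll M/H.$$
Each ideal $\lambda_j(w)\fc_j^{-1}$ has $O(\log Q)$ prime factors. It therefore has at most $\exp(3\cL^{1/3+0.01})\leq H^{1/2}$ divisors $\fm$ with $\Omega(\fm)\leq\cL^{0.01}$.

(b) If $K\neq\Qq$, then $\sigma(L_j[\fm],L_{j'}[\fm])$ does not depend on $\fm$. Let $K=\Qq$; we may assume that $T$ is large. An isogeny \eqref{isog} of norm at most $T$ has $|st|\leq T^2$ and
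$$\|m\theta\|\leq\xi,\qquad\text{where }\theta=t\alpha-s\alpha',\quad\xi=\frac{TM}{WW'}\ll TN^{-\eps}.$$
It suffices to show that each of the $O(T^4)$ pairs $(s,t)$ occurs for at most $MT^{-5}$ values $m\leq M$.

Suppose that some pair occurs more often. Then two of these values differ by some $1\leq h\leq2T^5$, so $\beta=\|h\theta\|\leq2\xi$. Along a progression modulo $h$, the point $m\theta$ moves around $\Rr/\Zz$ in steps of length $\beta$. If $\beta>0$, the number of solutions of $\|m\theta\|\leq\xi$ is therefore at most
$$h\Big(2+\frac{\beta M}{h}\Big)\Big(1+\frac{2\xi}{\beta}\Big)\leq\frac{8h\xi}{\beta}+4\xi M.$$
Comparing with $MT^{-5}$ gives $\beta\ll T^{11}/(WW')$, and this also holds if $\beta=0$. Now \eqref{isog} with $(hs,ht)$ and a suitable integer $\rho$ is an isogeny between $L_j$ and $L_{j'}$ of norm $O(T^{11})$, a contradiction. \qed

\section{Selecting prime factors by a sieve}

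Let $I(x)$ be the number of non-zero integral ideals of norm at most $x$. The next lemma is the only place where \cite{OA} is used.

\begin{lemma}\label{ideals}
\textup{(a)} For $E(0.4)\leq x\leq N$ the sum of $\log\Nm\fp$ over the primes of degree one and norm at most $x$ is $x(1+O(\cL^{-5}))$.

\textup{(b)} There is $c_K\gg\cL^{-1}$ such that $I(x)=c_Kx(1+O(E(1/3)^{-1}))$ for $N^{1/2}\leq x\leq N$.
\end{lemma}

\textbf{Proof.} For $K=\Qq$, part (a) is the prime number theorem and (b) is trivial. Otherwise let $\chi$ be the character of $K$, whose conductor is at most $4Q^2$. Since $L(s,\chi)\neq0$ for $\Re s>7/8$, the explicit formula gives
$$\sum_{p\leq x}\chi(p)\log p\ll x^{7/8}\log^2(Qx)\ll x^{0.9}\qquad(x\geq y:=E(0.4)).$$
This proves (a). By partial summation, $\log L(s,\chi)=\sum_{p\leq y}\chi(p)p^{-s}+O(1)$ in the region $\Re s\geq1-1/\log y$, $|\Im s|\leq y^{1/100}$. Hence $|L(s,\chi)|^{\pm1}\ll\cL$ there. Applying Perron's formula to $\zeta(s)L(s,\chi)$ and moving the contour to the boundary of this region, we obtain
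$$I(x)=L(1,\chi)x+O\big(x\cL^{O(1)}(y^{-1/100}+x^{-1/\log y})\big).$$
This proves (b). \qed\\

We use the $k+2$ disjoint ranges
$$R_*=[E(0.4),E(0.41)),\qquad R_r=[E(a+(2r+1)\eta),E(a+(2r+2)\eta))\quad(0\leq r\leq k).$$
A \emph{dense set at scale $P$} is a set of at least $P\cL^{-3}$ prime ideals of degree one, coprime to $M_0$, with norms in $[P,2P]$.

\begin{prop}\label{boxes}
Let $\fn$ be uniformly distributed among the ideals of norm at most $N$. Outside an event of probability $O(\cL^{-\eta})$ one can choose a random factorization
$$\fn=\fm\,\fl\,\fp_0\fp_1\cdots\fp_k$$
and partition the outcomes into \emph{boxes}, with the following properties.

\textup{(i)} On each box $\fm$ is constant, and $\fl,\fp_0,\dots,\fp_k$ are independent and uniformly distributed on dense sets $\cP_*,\cP_0,\dots,\cP_k$ at scales $P_*\in R_*$ and $P_r\in R_r$.

\textup{(ii)} The probability that one of the tuples
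$$\bL^{(r)}=\bL[\fm\,\fp_{r+1}\cdots\fp_k]\qquad(0\leq r\leq k)$$
is not admissible is $O(\cL^{-\eta/2})$.
\end{prop}

\textbf{Proof.} Call a prime \emph{useful} if it has degree one, is coprime to $M_0$, and has norm in one of the ranges. By Lemma \ref{ideals}(a), the sum of $1/\Nm\fp$ over the useful primes of any one range lies between $\eta\log\cL-O(1)$ and $\log\cL$. By Lemma \ref{ideals}(b),
\begin{equation}\label{divprob}
\mathrm{Prob}(\fd\mid\fn)=\frac{1+O(E(1/3)^{-1})}{\Nm\fd}\qquad(\Nm\fd\leq N^{1/2}).
\end{equation}
Inclusion-exclusion truncated after about $\cL^{0.01}$ steps (Brun's pure sieve) involves only such $\fd$. It shows that, with probability $1-O(\cL^{-\eta})$, the ideal $\fn$ has a useful prime factor in every range. By \eqref{divprob} we may also assume that no useful prime divides $\fn$ twice.

Select one useful prime factor from each range uniformly at random. As in Ramar\'e's identity, an outcome $(\fm,\fl,\fp_0,\dots,\fp_k)$ has probability
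$$I(N)^{-1}\prod_R(1+\omega_R(\fm))^{-1},$$
where $\omega_R$ counts the useful prime factors in the range $R$. This depends only on $\fm$. Given $\fm$, the only constraints on the selected primes are that they do not divide $\fm$ and that the total norm is at most $N$.

Cut the ranges into intervals $[P,P')$ with $1+\cL^{-1}\leq P'/P\leq1+3\cL^{-1}$. A box is specified by $\fm$ and by the intervals containing the norms of the selected primes. Discard the boxes in which some product would have norm exceeding $N$. This affects only ideals $\fn$ of norm at least $N(1-O(\cL^{-1}))$, which have probability $O(\cL^{-1})$. Each interval contains $\gg P\cL^{-2}$ primes of degree one, of which $O(\cL)$ divide $M_0\fm$. This proves (i).

Next, $\Omega(\fn)$ is at most one more than twice the number of prime powers of norm at most $N^{1/2}$ dividing $\fn$. By \eqref{divprob} its mean is $O(\log\cL)$, so $\Omega(\fn)\leq\cL^{0.01}$ with probability $1-O(\cL^{-\eta/2})$. Each $\bL^{(r)}$ equals $\bL[\fn\fd^{-1}]$ for some $\fd\mid\fn$ with $\Nm\fd\leq Z$. By Lemma \ref{counts} with $M=N/\Nm\fd$ and $T=Z$, the remaining probability in (ii) is
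$$\ll\frac1{I(N)}\sum_{\Nm\fd\leq Z}\frac{N}{\Nm\fd}H^{-1/2}\ll\cL^3H^{-1/2}.$$
This completes the proof. \qed

\section{Application of the polynomial method}

\subsection{Hecke neighbours}

All the tuples $\bL[\fn]$ lie in
$$\cY=\{\bx\in\cX^d\mid\phi_j(x_j)\subseteq x_{\pi(j)}\text{ for all }j\}.$$
The group $G^k$ acts on $\cY$ by $(g\bx)_j=\phi_j^{-1}g_{\pi(j)}\phi_jx_j$, and $\cY$ is a cover of $\cX^k$ of degree $Z_0^{O(1)}$. Its connected components are the $G^k$-orbits, and they are products of congruence quotients of $G$. Each component is given its invariant probability measure.

Let $\overline\Phi(\bx)$ be the mean of $\Phi$ over the component containing $\bx$, and put $\Phi_0=\Phi-\overline\Phi$. Then $|\Phi_0|\leq2$ and, since $\|\phi_j\|\|\phi_j^{-1}\|\leq Z_0^2$,
\begin{equation}\label{lip}
\Phi_0(g\bx)-\Phi_0(\bx)\ll Z_0^2\max_j\|g_j-1\|.
\end{equation}

Let $p\nmid M_0$ be a rational prime. A \emph{$p$-structure} on $\bx\in\cY$ is a choice of sublattices $x_j'\subset x_j$ of index $p$ for $j\leq k$. It determines the \emph{neighbour}
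$$\big(p^{-1/2}(x_j\cap\phi_j^{-1}x'_{\pi(j)})\big)_{j\leq d}\in\cY.$$
Using the reduced bases as in \eqref{neighbour}, we label the $p$-structures by the points of $\Pp^1(\Ff_p)^k$. If $\bL'=\bL[\fm]$ and $\fp$ has norm $p$, then $\bL'[\fp]$ is the neighbour of $\bL'$ with label $\bv(\bL')\bmod\fp$. Indeed, since $\phi_j$ is an isogeny, $L'_j[\fp]$ is contained in the $j$-th entry of that neighbour, and both lattices have covolume $1$.

For distinct primes $l_1,\dots,l_J\nmid M_0$, let $\widetilde\cY$ be the space of points of $\cY$ equipped with an $l_\nu$-structure for every $\nu$. For $p\nmid M_0l_1\cdots l_J$ these structures pass to the $p$-neighbours by intersection. By strong approximation, the preimage in $\widetilde\cY$ of a component of $\cY$ is connected. For the same reason, the $p$-neighbours of the points of one component all lie in one component.

On either space let $T_p$ be the average over the $(p+1)^k$ neighbours. It commutes with $G^k$. We use the following standard consequence of the spectral decomposition and the bounds for Hecke eigenvalues \cite{KS}, cf.\ \cite{COU}, which is uniform in the level. If $\Psi$ has mean zero and $L^2$-norm at most $1$ on every component, then on every component
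\begin{equation}\label{hecke}
\|T_p\Psi\|_2\leq2p^{-1/4}.
\end{equation}
The case of $k$ factors follows from that of one, since $T_p$ is a tensor product.

\subsection{The exceptional hypersurface}

Put
$$J=\lfloor\cL^{0.4}\rfloor,\qquad\kappa=\cL^{-0.01},\qquad\beta=E(0.37)^{-1}.$$
The degree of a Zariski closed subset of $(\Pp^1)^k$ is the sum of the degrees of its irreducible components in the Segre embedding.

\begin{lemma}\label{siegel}
Let $\cP$ be a dense set at a scale $P\in R_0$. For each rational prime $p\in[P,2P]$ let $\cB_p\subseteq\Pp^1(\Ff_p)^k$ have $O(\beta P^k)$ elements. There is a hypersurface in $(\Pp^1)^k$ of degree at most $P$ which contains every point $\bv=\bv(\bL[\fm])$, $\Nm\fm\leq N$, such that $\bv\bmod\fp\in\cB_{\Nm\fp}$ for at least $|\cP|/\cL$ primes $\fp\in\cP$.
\end{lemma}

\textbf{Proof.} Put $\Delta=\lfloor P/(\cL^5\log Q)\rfloor$. The integral forms of multidegree $(\Delta,\dots,\Delta)$ form a lattice of rank $(\Delta+1)^k$. Those which vanish modulo $p$ on $\cB_p$ for every $p$ form a sublattice of index at most
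$$\prod_pp^{|\cB_p|}\leq\exp(O(\beta P^{k+1})).$$
By Minkowski's theorem this sublattice contains a form $F\neq0$ with
$$\log|F|\ll\log P+\beta P^{k+1}\Delta^{-k}\ll\log P+\beta P(\cL^5\log Q)^k\ll P\cL^{-5}.$$
If $F(\bv)\neq0$, then by Lemma \ref{divisors} we have $F(\bv)\equiv0\bmod\fp$ for only $O(P\cL^{-5})$ primes $\fp$. This is less than $|\cP|/\cL$, so $F$ vanishes at all the points in question. \qed

\begin{prop}\label{hypersurface}
Let $\fl_1,\dots,\fl_J$ be primes of degree one, coprime to $M_0$, with distinct norms $l_\nu\in[E(0.4),2E(0.41)]$. Let $\cP_0$ be a dense set at a scale $P_0\in R_0$. There is a hypersurface $V\subset(\Pp^1)^k$ of degree at most $P_0^2$ such that
$$\Ee_{\fp\in\cP_0}\Big|\frac1J\sum_{\nu=1}^J\Phi_0(\bL'[\fp\fl_\nu])\Big|\leq4\kappa$$
for every admissible $\bL'$ with $\bv(\bL')\notin V$.
\end{prop}

\textbf{Proof.} We have $l_1\cdots l_J\leq Z_0$, so $\widetilde\cY$ has degree $Z_0^{O(1)}$ over $\cX^k$. Define $S:\widetilde\cY\to[-2,2]$ as the mean of the values of $\Phi_0$ at the $J$ neighbours determined by the $l_\nu$-structures.

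\emph{Large deviations.} Fix a component. Conditionally on $\bx\in\cY$, the $J$ terms of $S$ are independent, with means $T_{l_\nu}\Phi_0(\bx)$. We apply Hoeffding's inequality to $S$ minus its conditional mean, and Chebyshev's inequality with \eqref{hecke} to the conditional mean. It follows that the set $\Sigma=\{|S|>\kappa\}$ has measure at most
$$2\exp(-\kappa^2J/32)+O(\kappa^{-2}E(0.4)^{-1/2})\leq\beta$$
in each component.

\emph{Bad neighbours of one point.} Let $U\subset G^k$ be the set of $g$ with $\max_j\|g_j-1\|\leq Z_0^{-3}$. By \eqref{lip}, translation by $U$ changes $S$ by less than $\kappa$. Let $\tilde\bx\in\widetilde\cY$ satisfy $\Ht(x_j)\leq H$ for $j\leq k$, and let $p\in[P_0,2P_0]$ be prime. Such a $p$ exceeds $M_0$ and all $l_\nu$. For every $g\in U$, the proportion of $p$-neighbours of $\tilde\bx$ with $|S|>2\kappa$ is at most $T_p1_\Sigma(g\tilde\bx)$.

The injectivity radius at $\tilde\bx$ is $\gg H^{-1}$, so $U\tilde\bx$ has measure at least $Z_0^{-O(1)}$. We average over this set and use the Cauchy--Schwarz inequality and \eqref{hecke}. The proportion is then at most
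\begin{equation}\label{badprop}
\beta+Z_0^{O(1)}P_0^{-1/4}\leq2\beta.
\end{equation}

\emph{Cells.} A point $\tilde\bx$ as above is specified by two kinds of data. The first is the reduced bases of $x_1,\dots,x_k$, which are matrices of norm $O(H^{1/2})$. The second is discrete: the coordinates, in these bases, of the sublattices $\phi_j(x_j)$ and of the $l_\nu$-structures. We can therefore partition these points into $Z_0^{O(1)}$ cells, so that two points of a cell have the same discrete data and bases differing by some $g\in U$. Their $p$-neighbours with equal labels then differ by the same $g$.

Apply \eqref{badprop} to one point of a cell. We obtain sets $\cB_p\subseteq\Pp^1(\Ff_p)^k$ with $|\cB_p|\leq2\beta(p+1)^k$ such that, for every point of the cell, all neighbours with label outside $\cB_p$ satisfy $|S|\leq3\kappa$. Let $V$ be the union, over the cells, of the hypersurfaces given by Lemma \ref{siegel}. Its degree is at most $Z_0^{O(1)}P_0\leq P_0^2$.

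Finally, equip $\bL'$ with the $l_\nu$-structures defined by the $\fl_\nu$. At its neighbour with label $\bv(\bL')\bmod\fp$, the function $S$ equals $J^{-1}\sum_\nu\Phi_0(\bL'[\fp\fl_\nu])$. If $\bv(\bL')\notin V$, this is at most $3\kappa$ in absolute value for all but a proportion $\cL^{-1}$ of the $\fp\in\cP_0$. \qed

\section{Escape from subvarieties}

Let $\bL'$ be admissible, let $P\in R_1\cup\dots\cup R_k$, and let $\fp$ be a prime of degree one and norm $p\in[P,2P]$. For $j\leq k$, multiply the reduced basis of $L'_j[\fp]$ by $p^{1/2}$ and express it in the reduced basis of $L'_j$. The coordinates form the rows of an integer matrix $A_j(\fp)$ of determinant $p$. The sublattice contains $pL'_j$, so the entries are $O(PH)$, hence at most $P^2$. Writing $\bA(\fp)=(A_1(\fp),\dots,A_k(\fp))$ and $\bv(\bL')=(v_1,\dots,v_k)$, we have
\begin{equation}\label{action}
\bv(\bL'[\fp])=\bA(\fp)\bv(\bL').
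\end{equation}
Modulo $p$ the matrix $A_j(\fp)$ has rank one, and by \eqref{neighbour} its kernel is the line $v_j\bmod\fp$.

\begin{lemma}\label{coset}
A coset of a proper algebraic subgroup of $\PGL_2(\Cc)^k$ contains $\bA(\fp)$ for $O(P^{2/3})$ primes $\fp$ as above.
\end{lemma}

\textbf{Proof.} When bounding a set of primes $\fp$ we may assume, at the cost of a factor $2$, that their norms are distinct. We fix one member $\fp'$ of the set, and for the others we put
$$B_j(\fp)=\adj(A_j(\fp'))A_j(\fp).$$
This matrix has entries $O(P^4)$ and determinant $pp'$. Modulo $p$ it still has rank one and kernel $v_j\bmod\fp$.

By Lemmas \ref{norelation} and \ref{divisors}, we have the following fact.
\begin{itemize}
\item[$(*)$] A form as in Lemma \ref{norelation} with coefficients $P^{O(1)}$ vanishes at $\bv(\bL')\bmod\fp$ for only $O(\log Q)$ primes $\fp$.
\end{itemize}

1) We first show that for $j\leq k$ and $w,w'\in\Pp^1(\Cc)$ there are $O(P^{2/3})$ primes with $A_j(\fp)w=w'$. For these primes $B_j(\fp)$ fixes $w$, so $w$ is a zero of the integral quadratic form
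$$F_\fp(u)=\det(u,B_j(\fp)u).$$
This form is non-zero modulo $p$, because $B_j(\fp)$ is not scalar modulo $p$. It also satisfies $F_\fp(v_j)\equiv0\bmod\fp$. In particular $w$ is rational or quadratic, and its primitive minimal form $F$ has coefficients $O(P^4)$.

If $w$ is quadratic, then $F_\fp=bF$ with an integer $b$ prime to $p$. So $F(v_j)\equiv0\bmod\fp$, and $(*)$ applies.

If $w$ is rational, represent $w$ and $w'$ by primitive integer vectors. Then $A_j(\fp)w=bw'$ with an integer $b$, and multiplying by the adjugate shows that $b\mid p$. If $b=\pm p$, then $w$ spans the kernel modulo $p$. So $\det(w,v_j)\equiv0\bmod\fp$, and $(*)$ applies again.

If $b=\pm1$, the first row $m$ of $A_j(\fp)$ lies on one of two fixed affine lines. It represents a shortest vector of a sublattice of $L'_j$ of index $p$, which has length $O(P^{1/2})$. Distinct points of $L'_j$ are at distance at least $H^{-1/2}$, so there are $O((PH)^{1/2})$ possibilities for $m$. Each satisfies $m\cdot v_j\equiv0\bmod\fp$. By $(*)$ the number of primes is $O((PH)^{1/2}\log Q)=O(P^{2/3})$.

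2) Let $\mathsf H$ be a proper algebraic subgroup, and consider the primes with $\bA(\fp)$ in a given left coset of $\mathsf H$. (A right coset is a left coset of a conjugate.) Suppose that some projection of $\mathsf H$ to a factor is not onto. A proper algebraic subgroup of $\PGL_2(\Cc)$ has an orbit of at most $12$ points in $\Pp^1(\Cc)$, so the bound follows from 1).

3) Suppose that all these projections are onto. Since $\PGL_2(\Cc)$ is simple and its algebraic automorphisms are inner, Goursat's lemma provides $j\neq j'$ such that the projection of $\mathsf H$ to these two factors is the graph of a conjugation. As $B_j(\fp)$ and $B_{j'}(\fp)$ have the same determinant, there is a complex matrix $C\neq0$ with
$$B_{j'}(\fp)\,C=\pm C\,B_j(\fp)$$
for all our primes, where the sign may depend on $\fp$. With these signs fixed, this is a homogeneous linear system in four unknowns with integer coefficients $O(P^4)$. By Cramer's rule it has a non-zero integer solution $C$ with entries $O(P^{12})$. Applying the equation to $v_j$, we see that $Cv_j$ lies in the kernel of $B_{j'}(\fp)$ modulo $\fp$. Thus $\det(Cv_j,v_{j'})\equiv0\bmod\fp$, and $(*)$ completes the proof. \qed

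\begin{prop}\label{escape}
Fix a box as in Proposition \ref{boxes} and a hypersurface $V\subset(\Pp^1)^k$ of degree at most $P_0^2$. Conditionally on the box, the probability that all $\bL^{(r)}$ are admissible and $\bv(\bL^{(0)})\in V$ is $O(\cL^{-1})$.
\end{prop}

\textbf{Proof.} Let $\mathcal M_r$ be the set of $k$-tuples of non-singular integer matrices with entries at most $P_r^2$ in absolute value. Put $V_0=V$. For $1\leq r\leq k$ define
$$V_r=\bigcup\big(\bA^{-1}W\cap\bA'^{-1}W\big),$$
where $W$ runs over the irreducible components of $V_{r-1}$, and $\bA,\bA'$ run over the elements of $\mathcal M_r$ with $\bA^{-1}W\neq\bA'^{-1}W$. By induction $V_r$ has codimension at least $r+1$, so $V_k$ is empty. B\'ezout's inequality \cite[Example 12.3.1]{Fu} gives $\deg V_r\leq|\mathcal M_r|^2(\deg V_{r-1})^2$, whence $\deg V_r\leq P_r^{O(1)}$.

Fix $\fp_{r+1},\dots,\fp_k$ such that $\bL^{(r)}$ is admissible and $\bv=\bv(\bL^{(r)})\notin V_r$. By \eqref{action} we have $\bv(\bL^{(r-1)})=\bA(\fp_r)\bv$ with $\bA(\fp_r)\in\mathcal M_r$.

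Let $W$ be a component of $V_{r-1}$. Since $\bv\notin V_r$, all $\bA\in\mathcal M_r$ with $\bA\bv\in W$ give the same variety $W'=\bA^{-1}W$. They therefore lie in one coset of the stabilizer of $W'$. This stabilizer is a proper algebraic subgroup, because $\PGL_2(\Cc)^k$ acts transitively on $\Pp^1(\Cc)^k$. By Lemma \ref{coset}, the probability over $\fp_r$ that $\bv(\bL^{(r-1)})\in V_{r-1}$ is
$$\ll\frac{P_r^{2/3}\deg V_{r-1}}{|\cP_r|}\leq\cL^3P_{r-1}^{O(1)}P_r^{-1/3}\leq\cL^{-1}.$$

If $\bv(\bL^{(0)})\in V_0$, then there is an $r$ with $\bv(\bL^{(r)})\notin V_r$ and $\bv(\bL^{(r-1)})\in V_{r-1}$. Summing over $r$ proves the claim. \qed

\section{Equidistribution}

\subsection{Reduction to Hecke correspondences}

Fix a box from Proposition \ref{boxes}. The average of $\Phi_0(\bL[\fn])$ over the box equals the expectation of
$$\frac1J\sum_{\nu=1}^J\Phi_0(\bL^{(0)}[\fp_0\fl_\nu]),$$
where $\fl_1,\dots,\fl_J$ are independent and uniform in $\cP_*$. Their norms are distinct with probability $1-O(\cL^{-1})$.

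Fix such a choice, and let $V$ be the hypersurface of Proposition \ref{hypersurface}. It does not depend on $\fp_1,\dots,\fp_k$. By Propositions \ref{hypersurface} and \ref{escape}, the average over the box is at most $O(\kappa)$ plus twice the conditional probability that some $\bL^{(r)}$ is not admissible, in absolute value. Summing over the boxes and using Proposition \ref{boxes}(ii), we conclude that
\begin{equation}\label{structure}
\Ee_{\Nm\fn\leq N}\,\Phi(\bL[\fn])=\Ee_{\Nm\fn\leq N}\,\overline\Phi(\bL[\fn])+O(\cL^{-\eta/2}).
\end{equation}

\subsection{Proof of Theorem \ref{general}}

We may assume that $\sigma$ is large. Put $T=\min(\sigma^{1/12},Z)$. By Lemma \ref{counts}(b), all but a proportion $O(1/T)$ of the ideals $\fn$ satisfy $\sigma(L_j[\fn],L_{j'}[\fn])>T$ for all $j\neq j'$. Fix such an $\fn$, and let $\varrho$ be the probability measure on the component of $\cY$ containing $\bL[\fn]$. Its marginals are equal to $\mu$. We claim that for $j\neq j'$ and test functions $f,f'$,
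\begin{equation}\label{pairs}
\int f(x_j)f'(x_{j'})\,d\varrho(\bx)=\int f\,d\mu\int f'\,d\mu+O(T^{-c}).
\end{equation}

If $\pi(j)\neq\pi(j')$, the two coordinates are independent. Otherwise let $\psi$ be the smallest positive rational multiple of $\phi_{j'}^{-1}\phi_j$ which maps $x_j$ into $x_{j'}$. It is the same at all points of the component. At $\bL[\fn]$ it is an isogeny, so $\|\psi\|>T$.

The group $G$ acts transitively on pairs consisting of a lattice and a sublattice with cyclic quotient of order $n=|\det\psi|$. Hence, given $x_{j'}$, the lattice $\psi(x_j)$ is uniformly distributed among these sublattices. The left side of \eqref{pairs} is therefore
$$\langle T_n(f\circ g),f'\rangle=\langle f\circ g,T_nf'\rangle,$$
where $T_n$ is the corresponding averaging operator on $\cX$ and $g=n^{1/2}\psi^{-1}$. We have $\det g=\pm1$ and $\|g\|=n^{-1/2}\|\psi\|$.

If $n\geq T$, then \eqref{pairs} follows because $T_n$ has norm $O(n^{-1/4})$ on functions of mean zero. If $n<T$, then $\|g\|\geq T^{1/2}$. Since $T_nf'$ is again a test function, \eqref{pairs} then follows from the polynomial decay of matrix coefficients of Lipschitz functions \cite{Ra}. Together with \eqref{structure}, this proves the theorem for $d\leq2$, with the stated rate.

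For general $d$ we must show that any sequence of such measures $\varrho$ with $T\to\infty$ converges to $\mu^{\otimes d}$. The convergence is then uniform over test functions, as these are uniformly bounded and equicontinuous. The sequence is tight because its marginals are fixed. Each $\varrho$ is invariant and ergodic under a unipotent one-parameter subgroup of $G^d$, namely the image of a product of $k$ horocycle flows.

By the theorem of Mozes and Shah \cite[Theorem 1.1]{MoS}, every probability measure that is a limit of such measures is the invariant measure on a closed orbit of a closed subgroup of $G^d$. By \eqref{pairs}, the Lie algebra of this subgroup surjects onto every pair of factors. Since $\mathfrak{sl}_2(\Rr)$ is perfect, it is all of $\mathfrak{sl}_2(\Rr)^d$. So the limit is $\mu^{\otimes d}$. \qed

\subsection{Proofs of the main theorems}

We may assume that $\eps<1/3$.\\

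\textbf{Proof of Theorem \ref{main3}.} Let $L_j$ be $\fa_j$ rescaled to covolume $1$, with its natural marking. Then $\Ht(L_j)=\operatorname{Im}z_{\fa_j}$, all depths equal $\frac12|D|^{1/2}$, and $\sigma\to\infty$. So Theorem \ref{general} applies. \qed\\

\textbf{Proof of Theorems \ref{main1} and \ref{main2}.} Define $L_j$ by \eqref{model} with $\alpha=\alpha_j$ and $W^2=NY$. Its vectors have squared length $NY(c\alpha_j+e)^2+c^2/(NY)$ with $c,e\in\Zz$, so \eqref{dio2} gives $\Ht(L_j)\leq2N^{1-2\eps}$. Also $Y\leq\Dp(L_j[n])\leq NY$ for $n\leq N$. By \eqref{isog}, $\sigma$ is comparable to the minimum that tends to infinity in Theorem \ref{main2}. In the situation of Theorem \ref{main1} this minimum is at least $\min(s(q;\bb),N)$.

Hence Theorem \ref{general} applies to $\bL$ with any length $N'\in[N/\log N,N]$. Let $\mathcal E\geq1/\log N$ bound the resulting errors.

The lattice $g_{n/N}L_j[n]$, where $g_t=\mathrm{diag}(t^{1/2},t^{-1/2})$, lies above $n\alpha_j+i/Y$. For $1/\log N\leq\tau<1/2$, discard the $n\leq\tau N$ and cut the rest of the range into $O(\tau^{-2})$ intervals of length at most $\tau^2N$. On each interval we replace $g_{n/N}$ by a constant $g_t$, at a cost of $O(\tau)$. Since $\tau f_j\circ g_t$ is a test function, we may apply Theorem \ref{general} at both endpoints and subtract. The total error is $O(\tau+\tau^{-d-2}\mathcal E)$, and we choose $\tau=\mathcal E^{1/(d+3)}$. \qed\\

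\textbf{Proof of Theorem \ref{main4}.} For $b\in\Zz$ let $L(b)$ be the lattice $\Zz[i]$ marked over $\Qq$ by $\lambda(x+iy)=x-by$. It has height $1$ and depth $1+b^2$, and
$$L(b)[q]=q^{-1/2}\big(q\Zz+(b+i)\Zz\big)$$
lies above $(b+i)/q$. If $\sigma(L(b),L(b'))\leq T$, then $b'$ is the image of $b$ under a M\"obius transformation with integer coefficients bounded by $T$.

For integers $t,t'\in(N^2,2N^2]$ consider the $2d$ marked lattices $L(h_j(t))$ and $L(h_j(t'))$. They satisfy \eqref{hyp} with $\eps=1/2$ when $N$ is large.

A M\"obius transformation taking a non-constant polynomial to a polynomial is affine. So, by our hypothesis, for $j\neq j'$ a given transformation takes $h_j(t)$ to $h_{j'}(t)$ for only finitely many $t$. For any $j,j'$ and given $t$, it takes $h_j(t)$ to $h_{j'}(t')$ for $O(1)$ values of $t'$. Thus, for each fixed $T$, the $2d$ lattices have $\sigma>T$ for all but a proportion $O_T(N^{-2})$ of the pairs $(t,t')$.

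Let $\Phi$ be a product of $d$ test functions on $X$, and put $\Psi=\Phi-\int\Phi$. Expanding the square and applying Theorem \ref{general} with $d$ and with $2d$ factors, we find that
$$\Ee_{q\leq N}\Big|\Ee_{N^2<t\leq2N^2}\Psi\Big(\frac{h_1(t)+i}{q},\dots,\frac{h_d(t)+i}{q}\Big)\Big|^2\to0.$$
The inner average differs from the average over $t\bmod q$ by $O(1/N)$. Hence the latter tends to $0$ along a set of $q$ of density one. A diagonal argument over a countable family of $\Phi$ spanning a dense subspace of $C_c(X^d)$ completes the proof. \qed

\end{document}
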